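# Superscars in triangular billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogomolny and Schmit predicted that a channel of periodic orbits in a polygon carries true high-energy eigenfunctions, which behave as if the channel had Dirichlet walls. We prove that these *superscars* exist in almost every right triangle with smallest angle below 30°. For a density-one set of quantum numbers in an explicit range, the Bogomolny–Schmit state is asymptotic in $L^2$ to a single eigenfunction. We also prove that quantum unique ergodicity fails for almost every polygon that has a periodic orbit.

## 1. Introduction

### The problem and previous results

A periodic orbit in a polygon lies in a channel of parallel orbits, whose edges pass through vertices. Bogomolny and Schmit [BS] argued that repeated diffraction turns these edges into mirrors. Each channel should then support states $\sin(k\xi)\sin(\pi n\eta/w)$ that remain visible in true eigenfunctions as $k\to\infty$. In their main numerical example they found a spectral width of order $n^2k^{-1/2}$. See [B] for a survey and [LCP] for numerics in irrational triangles.

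The best rigorous results known to us are these.

* Cutting off a wave inside a channel gives a quasimode with error $O(1)$. Friedland and Ueberschär [FU] constructed momentum-localized quasimodes in every direction on rational polygons. Neither construction gives eigenfunctions.
* Eigenfunctions of a polygon cannot concentrate away from the vertices [HHM]. In a rational polygon, a density-one subsequence equidistributes in position [MR].
* Hassell, with Hillairet [H], disproved quantum unique ergodicity for almost every length of a partially rectangular billiard.
* Li and Zworski [LZ] found eigenfunctions concentrating in the rectangle of almost every stretched stadium, and remark that their argument extends to other partially rectangular domains. They do not show that an individual eigenfunction is close to an explicit mode.

The last two results stretch the domain along a pair of parallel sides, so they do not apply to triangles. To our knowledge, no superscar had been proved to exist in a non-integrable triangle, and quantum unique ergodicity was undecided for typical triangles.

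### Results

For $0<\alpha<\pi/6$ put
$$r=X\sin\alpha+Y\cos\alpha,\qquad s=X\cos\alpha-Y\sin\alpha,\qquad t=\tan\alpha .$$
Then $T_\alpha=\{X>0,\ Y>0,\ r<1\}$ is the right triangle with angle $\alpha$ and altitude 1. Its hypotenuse is $\{r=1,\ -t<s<\cot\alpha\}$.

Reflection in the legs produces a rhombus $R$, which contains the rectangle $\{|s|<t,\ |r|<1\}$. This rectangle is an unfolded channel of periodic orbits perpendicular to the hypotenuse.

For positive integers $m\equiv n \pmod 2$ set
$$\mu=\frac{m\pi}2,\qquad \kappa=\frac{n\pi}{2t},\qquad E_{m,n}=\mu^2+\kappa^2,$$
$$f(s)=t^{-1/2}\sin\big(\kappa(t-s)\big)\mathbf 1_{|s|<t},\qquad q=f(s)\sin\big(\mu(1-r)\big).$$
The Bogomolny–Schmit state is the folded function
$$\Psi_{m,n}(X,Y)=\sqrt2\,\big(q(X,Y)-q(-X,Y)\big)\quad\text{on }T_\alpha .$$

**Theorem 1.** *Fix $0<\varepsilon<1/4$. Let $\mathcal A$ be the set of pairs with $m\equiv n\pmod 2$ and $1\le n\le m^{1/4-\varepsilon}$. Call $(m,n)\in\mathcal A$ good for $\alpha$ if $T_\alpha$ has a simple Dirichlet eigenvalue $\lambda$, with normalized eigenfunction $u$, such that*
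$$|\lambda-E_{m,n}|\le n^2m^{-1/2+\varepsilon},\qquad \|u-\Psi_{m,n}\|_{L^2}^2\le n^2m^{-1/2+\varepsilon}.$$
*For almost every $\alpha\in(0,\pi/6)$, the proportion of good pairs among those with $m\le M$ tends to 1 as $M\to\infty$. The same holds among the pairs with any fixed $n$.*

Both errors are at most $m^{-\varepsilon}$. The state $\Psi_{m,n}$ is supported in $T_\alpha\cap\{s\le t\}$, which has the fraction $t^2(3-t^2)/(1+t^2)<2/3$ of the area. Thus at least $c\Lambda^{5/8-\varepsilon/2}$ eigenfunctions with $\lambda\le\Lambda$ have asymptotically all their mass there. Odd reflection gives superscars in almost every isosceles triangle with apex angle below 60° or above 120°.

Call a polygon *QUE* if every sequence of normalized Dirichlet eigenfunctions with $\lambda\to\infty$ has Liouville measure as its semiclassical measure in the interior. Periodic orbits are understood to avoid the vertices.

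**Theorem 2.** *For each $N\ge3$, Lebesgue-almost every simple $N$-gon that has a periodic billiard orbit is not QUE.*

By the theorems of Fagnano and Schwartz [S], this covers almost every triangle with angles at most 100°. Forni's preprint [Fo] states that every polygon has a periodic orbit. Granting this, *almost every polygon fails QUE*.

The preprint [O] states that every triangle with an angle irrational relative to $\pi$ is ergodic. Granting this, almost every triangle is quantum ergodic [ZZ], and Theorem 1 gives explicit exceptional sequences in ergodic billiards. Neither preprint is used in our proofs.

Theorem 1 treats one channel and almost every $\alpha<\pi/6$. We claim nothing for a prescribed angle, and we prove no lower bound for the spectral width.

### Method

We use the key idea of [LZ]. When a stretching parameter is made complex, an energy identity controls a derivative with no high-frequency loss. Positivity and the Poisson formula then transfer this control to an average over real parameters.

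The obstacle is that, for triangles, the derivative of the Laplacian in the parameter is the indefinite operator $\partial_y^2-\partial_x^2$. A third-order Rellich identity shows that this operator is nevertheless coercive on the span of the eigenfunctions with one energy and nearby parameters (§2). We run the Li–Zworski argument on that span (§3). The resulting estimate bounds the width of $\Psi_{m,n}$ (§4) and isolates a single eigenvalue (§5). For first-order Rellich identities on right triangles, see [CP].

Theorem 2 is independent and adapts Hassell's argument (§7).

## 2. A hidden positivity

Put $a=\sin^2\alpha\in(0,1/4)$, $b=1-a$, $x=\sqrt a\,X$ and $y=\sqrt b\,Y$. The unitary map $u\mapsto(ab)^{1/4}u(\sqrt aX,\sqrt bY)$ identifies the Dirichlet operator
$$H_a=-a\partial_x^2-b\partial_y^2\quad\text{on}\quad T=\{x>0,\ y>0,\ x+y<1\}$$
with $-\Delta$ on $T_\alpha$. We use the same letter for corresponding functions. Write
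$$W=\partial_aH_a=\partial_y^2-\partial_x^2,\qquad h_a(F,G)=\int_T(aF_xG_x+bF_yG_y).$$
Fix a compact interval $I\subset(0,1/4)$. Until §7, implied constants depend only on $I$ and $\varepsilon$.

**Regularity.** By odd reflection, an eigenfunction $u$ is smooth on $\overline T$ except at the two acute vertices. At distance $\rho$ from a vertex of $T_\alpha$ with angle $\vartheta<\pi/2$, the Fourier–Bessel expansion gives $|\nabla^ku|=O(\rho^{\pi/\vartheta-k})$, and $\pi/\vartheta>2$. So $u\in H^3$, and its derivatives of order at most two vanish at these vertices. Consequently no corner terms arise in the integrations by parts below.

**Boundary values.** Parametrize the hypotenuse by $(x,y)=(1-y,y)$, and let a prime denote $d/dy$ along it. Let $H_au=Eu$ with $u$ real, and put $w=Wu$. On the hypotenuse $u_x=u_y=:\psi$, and $\psi(0)=\psi(1)=0$.

There we also have $u_{xy}-u_{xx}=u_{yy}-u_{xy}=\psi'$ and $au_{xx}+bu_{yy}=0$. Hence
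$$u_{xx}=-2b\psi',\qquad u_{xy}=(a-b)\psi',\qquad u_{yy}=2a\psi',\qquad w=2\psi'. \tag{1}$$
Moreover $w_x=(u_{xy}+u_{xx})'$ and $w_y=(u_{yy}+u_{xy})'$. With $N_a=a\partial_x+b\partial_y$, this gives
$$N_aw=(2a-1)\psi''. \tag{2}$$
For $F,G$ vanishing on the legs, Green's formula reads
$$\langle H_aF,G\rangle=h_a(F,G)-\int_0^1(N_aF)\,G\,dy .$$

**Lemma 3.** *Let $u,\tilde u$ be real eigenfunctions of $H_a,H_{\tilde a}$ with the same eigenvalue $E$. Put $Z=x\partial_x+2y\partial_y$ and $\beta_a=(3-4a)x+2(1-4a)y$. Then*
$$2(1+b)E\langle u,\tilde w\rangle=2ab\langle w,\tilde w\rangle+\int_0^1\big(\beta_a\psi'-3\psi\big)\tilde\psi'\,dy+(a-\tilde a)\langle(Z+2+2a)w,\tilde w\rangle, \tag{3}$$
$$h_a(w,\tilde w)=E\langle w,\tilde w\rangle+\big(a-\tfrac12\big)\int_T(\tilde w_xw_y-\tilde w_yw_x). \tag{4}$$

*Proof.* The functions $Zu$, $w$ and $\tilde w$ vanish on the legs. From $-u_{xx}=Eu+bw$ and $-u_{yy}=Eu-aw$ we get
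$$(H_a-E)Zu=2(1+b)Eu-2ab\,w,\qquad WZu=(Z+2+2a)w-2Eu .$$
Comparing the weak equations for $u$ and $\tilde u$ gives $(a-\tilde a)\langle u,\tilde w\rangle=0$. Since $H_{\tilde a}=H_a+(\tilde a-a)W$, it follows that
$$\langle(H_{\tilde a}-E)Zu,\tilde w\rangle=2(1+b)E\langle u,\tilde w\rangle-2ab\langle w,\tilde w\rangle+(\tilde a-a)\langle(Z+2+2a)w,\tilde w\rangle .$$

Because $(H_{\tilde a}-E)\tilde w=0$ in $T$, the left side equals $\int_0^1(Zu\,N_{\tilde a}\tilde w-\tilde w\,N_{\tilde a}Zu)\,dy$. By (1), on the hypotenuse $Zu=(1+y)\psi$ and
$$N_{\tilde a}Zu=(1+b)\psi+(2ay-bx)\psi'-(\tilde a-a)\big((1+y)\psi\big)'.$$
Use (2) and integrate by parts once. The boundary integral becomes
$$\int_0^1\Big[(1-2a)\big((1+y)\psi\big)'-2(1+b)\psi-2(2ay-bx)\psi'\Big]\tilde\psi'\,dy .$$
The bracket equals $\beta_a\psi'-3\psi$. This proves (3).

By Green's formula, (1) and (2), we have $h_a(w,\tilde w)-E\langle w,\tilde w\rangle=(a-\frac12)\int_0^1\tilde w\,w'\,dy$. Stokes' theorem applied to $\tilde w\,dw$ gives (4). ∎

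By analytic perturbation theory [K, Ch. VII, §§3–4], there are analytic eigenvalue branches $\lambda_j(a)$ with a real orthonormal basis of eigenfunctions $u_j(a)$, also analytic in $a$. The weak equations give
$$\big(\lambda_j(a)-\lambda_k(\tilde a)\big)\langle u_j(a),u_k(\tilde a)\rangle=(a-\tilde a)\langle u_j(a),Wu_k(\tilde a)\rangle. \tag{5}$$
In particular $\lambda_j'=\langle Wu_j,u_j\rangle$. Taking $\tilde u=u$ in (3), we obtain
$$2(1+b)\lambda_j\lambda_j'=2ab\|Wu_j\|^2+\int_0^1\beta_a(\psi_j')^2\,dy .$$
The weight $\beta_a$ is positive on the closed hypotenuse exactly when $a<1/4$. Also $\psi_j\not\equiv0$, by unique continuation. Therefore **every branch satisfies $\lambda_j'>0$ on $(0,1/4)$**.

Fix an energy $E$ and an interval $J\subset I$. Let $\mathcal J$ be the set of $j$ such that $\lambda_j(a_j)=E$ for some $a_j\in J$, which is then unique. This set is finite, since $|\lambda_j'|\lesssim\lambda_j$. Put $v_j=u_j(a_j)$ and $\sigma_j=\lambda_j'(a_j)>0$. Formula (5), with a limit when $a_j=a_k$, gives
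$$\langle Wv_j,v_k\rangle=\sigma_j\delta_{jk}. \tag{6}$$

**Lemma 4.** *There is $c_0>0$ such that the following holds when $E\ge1$ and $|J|\le c_0E^{-1/2}$. Every $U$ in the complex span of the $v_j$ satisfies*
$$\|\psi_U'\|_{L^2(0,1)}^2\lesssim E\,\langle WU,U\rangle,$$
*where $\psi_U$ is the trace of $U_x$ on the hypotenuse.*

*Proof.* It suffices to treat $U=\sum\gamma_jv_j$ with real coefficients. Put
$$|\gamma|_*^2=\sum\sigma_j\gamma_j^2=\langle WU,U\rangle,\qquad Q(\gamma)=\|WU\|^2+E^{-1}\|\nabla WU\|^2+\|\psi_U'\|^2 .$$
Let $Q_*<\infty$ be the maximum of $Q$ on $|\gamma|_*=1$. Fix such a $\gamma$ and a point $a_0\in J$.

Apply (3) and (4) to $(v_j,v_k)$, multiply by $\gamma_j\gamma_k$, and sum. By (6), the left side of (3) sums to at most $4E$. In all other terms, replace $a_j$ and $a_k$ in the coefficients by $a_0$.

Each resulting error is bilinear in two vectors obtained from $\gamma$ by multiplying its entries by bounded factors. For one of the two vectors, these factors are $O(|J|)$. Since $|\cdot|_*$ is diagonal, the errors are $O(E^{1/2}|J|Q_*)$ in (3) and $O(E|J|Q_*)$ in (4).

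After summation, the term $\int\psi_U\psi_U'$ vanishes, and so does the Jacobian term with frozen coefficient. Hence
$$2a_0(1-a_0)\|WU\|^2+\int_0^1\beta_{a_0}(\psi_U')^2\,dy\le4E+CE^{1/2}|J|Q_*,$$
$$h_{a_0}(WU,WU)\le E\|WU\|^2+CE|J|Q_* .$$
Together these give $Q_*\le CE+CE^{1/2}|J|Q_*$. For small $c_0$ the last term can be absorbed. ∎

## 3. Averaging through a complex parameter

Given nonnegative quantities $F_j(a)$ attached to the eigenfunctions, define
$$D_{E,J}[F]=\sum_{j\in\mathcal J}\frac{F_j(a_j)}{\sigma_j}.$$
Changing variables on each increasing branch gives, for every Borel set $B$,
$$\int_J\ \sum_{\lambda_j(a)\in B}F_j(a)\,da=\int_BD_{E,J}[F]\,dE. \tag{7}$$

**Proposition 5.** *Let $E$ and $J$ be as in Lemma 4, and let $a\mapsto\phi_a\in L^2(0,1)$ be $C^1$. Then*
$$D_{E,J}\Big[\Big|\int_0^1\psi'\phi_a\,dy\Big|^2\Big]\lesssim\sup_{a\in J}\big(E\|\phi_a\|^2+\|\partial_a\phi_a\|^2\big).$$

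*Proof.* First let $\phi$ be independent of $a$, and put $\ell(U)=\int\psi_U'\phi\,dy$. For a complex parameter $\zeta$ with $\operatorname{Im}\zeta>0$, define
$$U_\zeta=\sum_{j\in\mathcal J}\frac{\overline{\ell(v_j)}}{\sigma_j(a_j-\zeta)}\,v_j,\qquad g(\zeta)=\ell(U_\zeta)=\sum_{j\in\mathcal J}\frac{|\ell(v_j)|^2}{\sigma_j(a_j-\zeta)} .$$
By (6), $U_\zeta$ solves $\langle(E-H_\zeta)U_\zeta,V\rangle=\overline{\ell(V)}$ for all $V$ in the span of the $v_j$. It satisfies the energy identity
$$\operatorname{Im}g(\zeta)=\operatorname{Im}\zeta\,\langle WU_\zeta,U_\zeta\rangle .$$
Lemma 4 gives $|g|^2\lesssim E\|\phi\|^2\operatorname{Im}g/\operatorname{Im}\zeta$, and hence $|g|\lesssim E\|\phi\|^2/\operatorname{Im}\zeta$.

Now $\operatorname{Im}g$ is the Poisson integral of a positive measure on $J$. At $\zeta=a_0+i|J|$, with $a_0\in J$, it is at least $(2|J|)^{-1}\sum|\ell(v_j)|^2/\sigma_j$. This proves the claim for constant $\phi$.

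In general,
$$\Big|\int\psi_{v_j}'\phi_{a_j}\Big|^2\le2\Big|\int\psi_{v_j}'\phi_{a_0}\Big|^2+2|J|\int_J\Big|\int\psi_{v_j}'\,\partial_a\phi_a\Big|^2da .$$
Divide by $\sigma_j$, sum, and apply the constant case, using $|J|^2E\lesssim1$. ∎

**Conventions for §§4–6.** Let $(m,n)\in\mathcal A$ with $m$ large. Write $\Psi=\Psi_{m,n}$ and
$$\delta=\mu^{-1/2+\varepsilon/12},\qquad \Gamma=n^2\mu\delta^3=n^2\mu^{-1/2+\varepsilon/4}.$$
Let $\Pi_\eta$ be the spectral projector onto $[E_{m,n}-\eta,E_{m,n}+\eta]$.

Partition $I$ into $O(\mu)$ intervals $J$ of length at most $c_0/(2\mu)$. Proposition 5 applies to each of them for $E\in[\mu^2/2,2\mu^2]$. On each $J$, the function $E_{m,n}(a)$ differs from a constant $E_J$ by $O(n^2/\mu)=o(\Gamma)$.

We now work on $T_\alpha$ and extend eigenfunctions oddly to $R$. The extensions are invariant under $(s,r)\mapsto(-s,-r)$. So is $q$, because $m\equiv n\pmod2$. Since $\|q\|_{L^2(R)}=1$,
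$$\|\Psi\|^2=1-4\int_{T_\alpha}q(X,Y)\,q(-X,Y)=1+O(n/\mu). \tag{8}$$
Indeed, the integrand is $\cos(2\mu X\sin\alpha)-\cos(2\mu-2\mu Y\cos\alpha)$ times a bounded function with Lipschitz constant $O(n)$.

For an eigenfunction $u$ with eigenvalue $\lambda$, put $\mu_l=l\pi/2$ and
$$c_l(s)=\int_{-1}^1u(s,r)\sin\big(\mu_l(1-r)\big)\,dr,\qquad |s|\le t .$$
Then $-c_l''=(\lambda-\mu_l^2)c_l$. Both $c_m$ and $f$ have parity $(-1)^{m+1}$. Unfolding, and then integrating by parts, gives
$$\langle u,\Psi\rangle=\frac1{\sqrt2}\int_{-t}^tc_mf\,ds,\qquad(\lambda-E_{m,n})\langle u,\Psi\rangle=-\kappa\sqrt{2/t}\;c_m(t). \tag{9}$$

## 4. The spectral width

**Proposition 6.** *For $\Gamma\le\eta\le1$,*
$$\int_I\|(1-\Pi_\eta)\Psi\|^2\,da\lesssim\Gamma/\eta .$$

This is the tail bound of a Breit–Wigner law of width $\Gamma$. Up to the factor $\mu^{\varepsilon/4}$, the width has the order found in [BS].

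*Proof.* By (9), we must estimate $c_m(t)$. We express it through the Neumann data, using a test function on the triangle $R_+=R\cap\{s>t\}$.

**The test function.** Choose a smooth $\chi$ equal to 1 near 0 and vanishing on $[1,\infty)$. Set
$$G(z)=z\chi(z/\delta),\qquad S_l(\rho)=\frac1{l!}\,\partial_\Lambda^l\sin(\rho\sqrt\Lambda)\Big|_{\Lambda=\mu^2},\qquad \Phi=\sum_{l=0}^LG^{(2l)}(s-t)\,S_l(1-r).$$
We have $|G^{(k)}|\lesssim\delta^{1-k}$ on $[0,\infty)$. Also $S_l(\rho)=\mu^{-l}\operatorname{Im}(e^{i\mu\rho}P_l(\rho))$, where $P_l$ is a polynomial of degree $l$ with bounded coefficients.

Since $S_l''+\mu^2S_l=-S_{l-1}$, with $S_{-1}=0$, the sum telescopes:
$$F:=(\Delta+\mu^2)\Phi=G^{(2L+2)}(s-t)\,S_L(1-r).$$
Because $\mu\delta^2=\mu^{\varepsilon/6}$, we can fix $L=L(\varepsilon)$ so that, in $L^2(R_+)$,
$$\|F\|\lesssim\mu^{-1},\qquad\|\Phi\|\lesssim\delta^{3/2}.$$

**Its boundary values.** The function $\Phi$ vanishes on the sides $r=1$ and $s=t$. On the latter, $\partial_s\Phi=\sin(\mu(1-r))$.

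The third side of $R_+$ is the mirror image of the hypotenuse. It is parametrized by
$$1-r=2y,\qquad s-t=2(1-y)\cot2\alpha,\qquad0<y<1 .$$
On it, the outward normal derivative of $u$ times arclength equals $-(ab)^{-1/4}\psi\,dy$.

Along this side $\Phi=\operatorname{Im}(e^{2i\mu y}A_a(y))$. Here $A_a$ is supported where $1-y\lesssim\delta$, and $|A_a|\lesssim\delta$, $|A_a'|\lesssim1$. The same bounds hold for $\partial_aA_a$.

Let $\Theta_a(y)$ be the primitive of $\Phi$ along this side with $\Theta_a(0)=0$. It is supported where $1-y\lesssim\delta$. One integration by parts gives $|\Theta_a|+|\partial_a\Theta_a|\lesssim\delta/\mu$. Proposition 5 therefore yields
$$D_{E,J}\Big[\Big|\int\psi'\Theta_a\,dy\Big|^2\Big]\lesssim\delta^3,\qquad E\in[\mu^2/2,2\mu^2]. \tag{10}$$

**The estimate.** Green's formula on $R_+$ gives
$$c_m(t)=-\int_{R_+}u\,\big(F+(\lambda-\mu^2)\Phi\big)-(ab)^{-1/4}\int_0^1\psi'\Theta_a\,dy .$$
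Combining this with (9),
$$|\langle u_j,\Psi\rangle|^2\lesssim n^2|\langle u_j,\Phi\rangle_{R_+}|^2+n^2\,\frac{|\langle u_j,F+\kappa^2\Phi\rangle_{R_+}|^2+\big|\int\psi_j'\Theta_a\,dy\big|^2}{(\lambda_j-E_{m,n})^2}.$$

Sum over those $\lambda_j\in[\mu^2/2,2\mu^2]$ with $|\lambda_j-E_{m,n}|>\eta$. By Bessel's inequality on $R$, the two interior terms contribute
$$\lesssim n^2\delta^3+n^2\eta^{-2}(\mu^{-2}+n^4\delta^3)\lesssim\Gamma/\eta .$$
Here we used $1\ge\eta\ge\Gamma\ge n^2\mu^{-1/2}$ and $n^2\lesssim\mu^{1/2}$.

By (7) and (10), the integral over $I$ of the boundary terms is
$$\lesssim n^2\sum_J\int_{|E-E_J|>\eta/2}\frac{\delta^3\,dE}{(E-E_J)^2}\lesssim\frac{n^2\mu\delta^3}\eta=\frac\Gamma\eta .$$

It remains to treat $\lambda_j\notin[\mu^2/2,2\mu^2]$. The functional $u\mapsto c_m(t)$ is uniformly bounded on $H_0^1(T_\alpha)$ by the trace theorem. Hence $\sum_j|c_m[u_j](t)|^2/\lambda_j\lesssim1$. In the remaining range $\lambda_j(\lambda_j-E_{m,n})^{-2}\lesssim\mu^{-2}$. By (9), these eigenvalues contribute $O(n^2\mu^{-2})$, which is $O(\Gamma/\eta)$. ∎

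## 5. Isolating one eigenvalue

**Proposition 7.** *There is $\eta_0>0$ such that, for $\Gamma\le\eta\le\eta_0$,*
$$\big|\{a\in I:\operatorname{rank}\Pi_\eta\ge2\}\big|\lesssim\eta\log\mu .$$

For a real normalized eigenfunction, let $p(s)=\lambda^{-1/2}\partial_ru(s,1)$ on the hypotenuse, extended by zero to $\mathbb R$. Rellich's identity for the field $X\partial_X+Y\partial_Y$ gives $\|p\|^2=2$.

Put $K=\mu^{2/5}$. Let $p^0$ be the part of $p$ with parity $(-1)^{m+1}$ and frequencies in $[-K,K]$. Define the *defect*
$$d=\|p-p^0\|^2 .$$
We show that the defect is small on average, and that a small defect forces $u$ to be close to $\pm\Psi$.

**Lemma 8.** *If $|E-\mu^2|\lesssim\mu^{1/2}$, then $D_{E,J}[d]\lesssim\mu^{-1}\log\mu$.*

*Proof.* Write $D=D_{E,J}$ and $\hat p(k)=\int pe^{-iks}ds=p_c(k)-ip_s(k)$, with $p_c,p_s$ real. On the hypotenuse $s=(b-y)/\sqrt{ab}$. Integrating by parts,
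$$|\hat p(k)|=\frac{(ab)^{1/4}}{\sqrt E\,|k|}\,\Big|\int_0^1\psi'(y)\,e^{iky/\sqrt{ab}}\,dy\Big| .$$
So Proposition 5 gives
$$D\big[|\hat p(k)|^2\big]\lesssim\big(\inf\nolimits_J|k|\big)^{-2} \tag{11}$$
whenever $k=k(a)$ satisfies $|k|+|\partial_ak|\lesssim\mu$.

Fix a small constant $c_1>0$. Substituting $\xi=k/\sqrt{ab}$ and using the test functions $e^{i\xi y}$, which do not depend on $a$, we also get
$$D\Big[\int_{|k|\ge c_1\mu}|\hat p|^2\,dk\Big]\lesssim\mu^{-1}. \tag{12}$$

For $|k|\le c_1\mu$ we test the equation against plane waves, as in Fokas's "global relation" [Fk]. Put
$$\omega=\sqrt{E-k^2},\qquad\xi_1=\omega\sin\alpha+k\cos\alpha,\qquad\xi_2=\omega\cos\alpha-k\sin\alpha .$$
The function $2\sin(\xi_1X)\sin(\xi_2Y)$ solves the same Helmholtz equation as $u$ and vanishes on the legs. By Green's formula, its restriction to the hypotenuse is orthogonal to $p$. That restriction is
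$$\cos(\text{const}+k_+s)-\cos(\omega+ks),\qquad\text{where }k_\pm=\omega\sin2\alpha\pm k\cos2\alpha .$$
Using both $k$ and $-k$, we obtain $|p_c(k)\cos\omega\mp p_s(k)\sin\omega|\le|\hat p(k_\pm)|$. For small $c_1$ we have $k_\pm\asymp\mu$, so (11) gives
$$D\big[p_c(k)^2\big]\cos^2\omega+D\big[p_s(k)^2\big]\sin^2\omega\lesssim\mu^{-2}. \tag{13}$$
Put $\theta=\mu-\omega=(k^2+\mu^2-E)/(\mu+\omega)$, and recall that $2\mu=m\pi$.

*The range $|k|\le K$.* Here $\theta=o(1)$. So (13) bounds $D[p_s^2]$ when $m$ is odd and $D[p_c^2]$ when $m$ is even. In each case this is the part of the wrong parity. Its contribution is $O(K\mu^{-2})$.

*The range $K\le|k|\le c_1\mu$.* Here $\theta\asymp k^2/\mu$ and $|dk|\asymp(\mu/\theta)^{1/2}|d\theta|$. By (11) and (13),
$$D\big[|\hat p(k)|^2\big]\lesssim\min\big(k^{-2},\ \mu^{-2}|\sin2\theta|^{-2}\big).$$
The part $\theta\le\pi/4$ contributes $\lesssim\int_K^\infty k^{-4}dk\lesssim\mu^{-6/5}$. For $1\le l\lesssim\mu$, the part $|\theta-l\pi/2|\le\pi/4$ contributes
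$$\lesssim(\mu/l)^{1/2}\int_{\mathbb R}\min\big((l\mu)^{-1},\ \mu^{-2}\tau^{-2}\big)\,d\tau\lesssim(l\mu)^{-1}.$$

Sum over $l$, add (12), and apply Plancherel's theorem. ∎

**Lemma 9.** *There are $d_0,\eta_0>0$ such that, for large $m$, every real normalized eigenfunction with $|\lambda-E_{m,n}|\le\eta_0$ and $d\le d_0$ satisfies $|\langle u,\Psi\rangle|^2\ge2/3$.*

*Proof.* The function $p$ vanishes for $s<-t$, and $p^0$ is even or odd. Hence $\|p^0\|_{L^2(|s|>t)}\lesssim\sqrt d$. Bernstein's inequality gives $\|p^0\|_\infty^2\lesssim K$.

Let $\varphi\in C_c^\infty(-t,t)$ be $p^0$ times a standard cutoff that equals 1 on $|s|\le t-\mu^{-9/20}$. Then
$$\|p-\varphi\|\lesssim e:=\sqrt d+\mu^{-1/40},\qquad\|\varphi''\|\lesssim\mu^{9/10}.$$

The function $r\mapsto\int u(s,r)\varphi(s)\,ds$ is smooth on $[-1,1]$ and vanishes at both ends. Its sine series may therefore be differentiated termwise, which gives
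$$\langle p,\varphi\rangle=-\lambda^{-1/2}\sum_{l\ge1}\mu_l\langle c_l,\varphi\rangle .$$
For $l\ne m$ we have $(\lambda-\mu_l^2)\langle c_l,\varphi\rangle=-\langle c_l,\varphi''\rangle$. Since $0<\lambda-\mu^2\lesssim\mu^{1/2}$, we also have $\mu_l/|\lambda-\mu_l^2|\lesssim|l-m|^{-1}$. Moreover $\sum\|c_l\|^2\le\|u\|_{L^2(R)}^2=4$.

By Cauchy–Schwarz, the terms with $l\ne m$ total $O(\mu^{-1}\|\varphi''\|)=O(\mu^{-1/10})$. Thus
$$2-O(e)\le\|c_m\|\big(\sqrt2+O(e)\big),\qquad\text{and so}\qquad\|c_m\|\ge\sqrt2-O(e).$$

By its equation and parity, $c_m$ is a multiple of $\cos\kappa_1s$ for $m$ odd and of $\sin\kappa_1s$ for $m$ even. Here $\kappa_1=\sqrt{\lambda-\mu^2}=\kappa+O(\eta_0)$. In these two cases, $f$ equals $\pm t^{-1/2}\cos\kappa s$ and $\pm t^{-1/2}\sin\kappa s$ respectively. Hence $|\langle c_m,f\rangle|\ge(1-O(\eta_0))\|c_m\|$.

By (9), $|\langle u,\Psi\rangle|\ge1-O(e+\eta_0)$. Choose $d_0$ and $\eta_0$ small. ∎

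*Proof of Proposition 7.* By (7) and Lemma 8, summed over the $O(\mu)$ intervals $J$,
$$\int_I\ \sum_{|\lambda_j-E_{m,n}|\le\eta}d_j\,da\lesssim\eta\log\mu .$$
So outside a set of measure $O(\eta\log\mu)$, every $u_j$ in the window has $d_j\le d_0$. If there were two of them, Lemma 9 and Bessel's inequality would give $\|\Psi\|^2\ge4/3$. This contradicts (8). ∎

## 6. Proof of Theorem 1

Put $\eta_1=\mu^{-\varepsilon/4}$ and $\eta_2=\Gamma\mu^{\varepsilon/2}=n^2\mu^{-1/2+3\varepsilon/4}$. For large $m$ we have $\Gamma\le\eta_2\le\eta_1\le\eta_0$.

Apply Propositions 6 and 7, together with (8) and Chebyshev's inequality. Outside a subset of $I$ of measure $O(\mu^{-\varepsilon/4}\log\mu)$,
$$\operatorname{rank}\Pi_{\eta_1}\le1,\qquad\|(1-\Pi_{\eta_1})\Psi\|^2\le\eta_2,\qquad\Pi_{\eta_2}\Psi\ne0 .$$
For such $a$, the larger window contains exactly one eigenvalue. It is simple and lies within $\eta_2$ of $E_{m,n}$. By (8), the eigenfunction $u=\Pi_{\eta_1}\Psi/\|\Pi_{\eta_1}\Psi\|$ satisfies $\|u-\Psi\|^2\lesssim\eta_2$. So $(m,n)$ is good once $m$ is large.

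Let $B_k(a)$ be the proportion of pairs in $\mathcal A$ with $2^k\le m<2^{k+1}$ that are not good. Our bounds are uniform in $n$, so $\int_IB_k\,da\lesssim2^{-k\varepsilon/5}$. These integrals are summable, and therefore $B_k(a)\to0$ for almost every $a\in I$. The same argument applies with $n$ fixed.

Exhaust $(0,1/4)$ by compact intervals. The change of variable $a=\sin^2\alpha$ preserves null sets. ∎

## 7. Proof of Theorem 2

Describe a polygon by its vertices $z\in\mathbb R^{2N}$.

**Step 1: the orbit length varies at fixed area.** Take a primitive periodic orbit, traversed twice if it has an odd number of reflections. Let $\ell$ be the resulting length. The product of the reflections in its sequence of sides is a translation of length $\ell$.

For a fixed sequence of sides, this product depends rationally on $z$. Its linear part is therefore the identity either for all $z$ or only on a null set. There are countably many sequences, so we may fix one of the first kind.

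The polygons that have a periodic orbit with this sequence form an open set $O$, since the unfolded segment avoids the vertices. On $O$ we have $\ell^2=\mathcal L(z)$, the squared length of the translation. The function $\mathcal L$ is rational, homogeneous of degree 2, and nonnegative at all real points where it is defined.

Consider the measure-preserving flows $z\mapsto e^{\tau A}z$, where $A$ is one of
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
They generate $SL_2(\mathbb R)$. If both preserved $\mathcal L$, then $\mathcal L(gz)=\det g\cdot\mathcal L(z)$ would hold for $\det g>0$. By rationality it would also hold for $\det g<0$, which contradicts nonnegativity. So we can fix $A$ such that the derivative $\partial_A\mathcal L$ along the flow is nonzero almost everywhere.

**Step 2: few eigenvalues in a window.** Now let $\lambda_j$ denote the ordered eigenvalues. By min–max, each $\log\lambda_j$ is 2-Lipschitz along the flow. Where its derivative exists, it equals $-2\lambda_j^{-1}\int A\nabla u\cdot\nabla u$ for some real normalized eigenfunction $u$.

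For a QUE polygon this quantity tends to zero. Indeed, $A$ is traceless, and no part of $\lambda_j^{-1}\|\nabla u\|^2=1$ escapes to the boundary, because Liouville measure has full mass in the interior. Hence almost every QUE polygon in $O$ belongs to the Borel set
$$\mathcal Z=\{z\in O:\ \partial_A\mathcal L\ne0,\ \text{all }\partial_A\log\lambda_j\text{ exist and tend to }0\}.$$

Put $E_m=(2\pi m/\ell)^2$. We claim that almost every $z\in\mathcal Z$ satisfies
$$\liminf_{m\to\infty}\#\{j:|\lambda_j-E_m|\le K\}<\infty\quad\text{for every }K\in\mathbb N. \tag{14}$$

Suppose not. By Fubini's theorem, some flow line meets the exceptional set in positive measure. Apply Egorov's theorem, and reverse the flow if necessary. We obtain a compact flow interval in $O$, a subset $\mathcal Z_1$ of exceptional points with positive measure, and constants $c>0$ and $j_0$. For $j\ge j_0$, the function $F_{j,m}=\log(\lambda_j/E_m)$ has derivative at least $c$ on $\mathcal Z_1$, and at least $-2$ almost everywhere on the interval.

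By Lebesgue's density theorem, $\mathcal Z_1$ has a subset $\mathcal Z_2$ of positive measure such that $\mathcal Z_1$ fills a prescribed proportion, close to 1, of every interval with endpoints in $\mathcal Z_2$. We may therefore arrange that
$$F_{j,m}(\tau')-F_{j,m}(\tau)\ge\tfrac c2(\tau'-\tau)\qquad\text{for }\tau<\tau'\text{ in }\mathcal Z_2 .$$
So for fixed $K$, each set $\{\tau\in\mathcal Z_2:|\lambda_j-E_m|\le K\}$ has measure $O(m^{-2})$.

For large $m$, Weyl's law shows that only indices $j_0\le j\le Cm^2$ occur. The count in (14) therefore has bounded integral over $\mathcal Z_2$. By Fatou's lemma, (14) holds almost everywhere on $\mathcal Z_2$. This contradiction proves the claim.

**Step 3: (14) excludes QUE.** This is the Heller–O'Connor–Zelditch argument; see [Z] and [H]. Choose a thin strip of parallel orbits of primitive length $\ell$ that embeds in phase space. Let $r$ and $s$ be longitudinal and transverse coordinates on it.

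Take a nonzero smooth $\chi(s)$ supported inside the strip. Fold $\chi(s)e^{2\pi imr/\ell}$ into the polygon, changing sign at each reflection. The result $v_m$ lies in the domain of the Dirichlet Laplacian, and $\|(\Delta+E_m)v_m\|=O(1)$.

The function $v_m$ is a finite sum of plane waves with fixed directions and fixed $L^2$ amplitudes, up to constant phases. Overlapping terms have different directions, so $\|v_m\|$ tends to a positive limit.

For large $K$, at least half of $\|v_m\|^2$ lies in the window $|\lambda-E_m|\le K$. By (14), along a subsequence there are normalized eigenfunctions $u_m$ in these windows with $|\langle u_m,v_m\rangle|\ge c'>0$.

If the $u_m$ equidistributed, these inner products would tend to zero, because Liouville measure gives no mass to a finite set of directions. So the polygon is not QUE. By Step 2, the QUE polygons in $O$ form a null set. ∎
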